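\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand\YY{{\mathcal Y}}
\newcommand\sE{{}^*\!E}
\newcommand\sB{{}^*\!B}
\newcommand\sG{{}^*G}
\newcommand\heading[1]{\par\bigskip\noindent{\bf #1}\par\nopagebreak\smallskip}

\begin{document}

\title[Flaring complexes of hyperbolic groups]{A combination theorem for flaring complexes of hyperbolic groups and Cannon-Thurston maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{20F65, 20F67}
\keywords{Complexes of groups, Cannon-Thurston map, hyperbolic groups, flaring}
\maketitle

A complex of groups \cite[III.$\mathcal C$]{BH} records an action on a simply connected complex, as a graph of groups records an action on a tree. For graphs of hyperbolic groups with qi embedded edge groups, flaring is sufficient for hyperbolicity by Bestvina and Feighn \cite{BF} and necessary by Gersten \cite{Ger}. M.~Kapovich \cite[Problem 90]{Kap} asked for an extension to complexes of groups. Throughout, $G(\YY)$ is a developable complex of groups over a finite connected simplicial complex $Y$, with fundamental group $G$ and universal cover $B$, and we assume:

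\smallskip
(H1) {\em The local groups are hyperbolic and the local maps are qi embeddings.}
\smallskip

\noindent Beyond graphs, answers have been available in two situations. If the local maps have finite index images, then $B$ is locally finite and the theorem of Mj and Sardar on metric bundles \cite{MS} applies. The other situation is that of an {\em acylindrical} action: for some $k$, any two vertices of $B$ at distance at least $k$ have finite common stabilizer.

\smallskip
{\bf Theorem} (Martin \cite{Mar14,Mar15}). {\em Assume \textup{(H1)}. If $B$ is CAT(0) and hyperbolic and $G$ acts on it acylindrically, then $G$ is a hyperbolic group in which the local groups are quasiconvex.}
\smallskip

Martin and Osajda \cite{MO} replaced the CAT(0) condition by combinatorial ones, and there are relatively hyperbolic versions \cite{PP,Ali}. All of these assume acylindricity. In the first part of this paper we remove both acylindricity and nonpositive curvature. Our only requirement on $B$ is a linear isoperimetric inequality:

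\smallskip
(H2) {\em There is $A$ such that every edge loop of length $l$ in $B$ bounds a disc diagram with at most $Al$ triangles.}
\smallskip

{\bf Remark.} By \cite[III.H.2]{BH}, (H2) holds if and only if the $1$-skeleton of $B$ is hyperbolic and loops of bounded length have bounded area. The second condition is automatic if $B$ is a tree or is locally finite. It also holds if $B$ is CAT(0) with finitely many shapes, by simplicial approximation of the geodesic cone on a loop. So (H2) covers the settings of \cite{BF}, \cite{MS} and Martin's theorem. The examples at the end show that it cannot be weakened to hyperbolicity of $B$.

\smallskip
Choose finite generating sets for the stabilizers of representatives of the vertex orbits, and transport them by conjugation. For a vertex $x$ and $g\in G_x$, let $\ell_x(g)=\lim |g^j|/j$ be the stable word length of $g$ in $G_x$. For $g\in G$ of infinite order, let $B_g$ be the graph formed by the vertices and edges of $B$ that are fixed by some positive power of $g$. If $g^j$ fixes $x$, put $\ell_x(g)=\ell_x(g^j)/j$. The next condition is modelled on the flaring of annuli in \cite{BF}.

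\smallskip
{\bf Definition.} {\em $G(\YY)$ flares if there is $\nu\ge1$ such that, for every $g\in G$ of infinite order and every geodesic $x_{-\nu},\dots,x_\nu$ of the graph $B_g$,}
$$2\,\ell_{x_0}(g)\le \max\{\ell_{x_{-\nu}}(g),\ \ell_{x_\nu}(g)\}.$$

\begin{theorem}\label{comb}
Assume \textup{(H1)} and \textup{(H2)}. Then $G$ is hyperbolic if and only if $G(\YY)$ flares.
\end{theorem}

For the proof we view a Cayley graph $E$ of $G$ as fibred over $B$, and shrink the fibres by a large factor $n$. An ultrapower of $E$ turns out to be a tree-like union of copies of $E$. This and flaring give a subquadratic filling estimate at any fixed scale, once $n$ is large. Gromov's local-to-global principle then gives hyperbolicity.

\begin{cor}\label{acyl}
Assume \textup{(H1)} and \textup{(H2)}. If $G$ acts acylindrically on $B$, then $G$ is hyperbolic and the local groups are quasiconvex in $G$.
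\end{cor}

The second part concerns a question of Sardar and Tomar \cite{ST21}, \cite[Problem 2]{ST23}.

\smallskip
{\bf Question.} Restrict $G(\YY)$ to a connected subcomplex $Y_1$ of $Y$. Let $H$ and $B_1$ be the fundamental group and universal cover of the restriction. Suppose that $G$ is hyperbolic and $H\to G$ is injective, so that $B_1\subset B$. When is $H$ hyperbolic with a Cannon-Thurston map $\partial H\to\partial G$?
\smallskip

A map $f$ between hyperbolic graphs satisfies {\em Mitra's criterion} if, given a base vertex $o$ and $M>0$, there is $M'$ with this property: whenever a geodesic $[p,q]$ avoids the $M'$-ball about $o$, every geodesic $[fp,fq]$ avoids the $M$-ball about $fo$. Such a map extends continuously to the boundaries, that is, it admits a Cannon-Thurston map \cite[Lemma 2.1]{Mit}.

Sardar and Tomar \cite{ST21} answered the question under Martin's hypotheses, when $B_1$ is CAT(0) and hyperbolic and $B_1\to B$ satisfies Mitra's criterion. They later proved the following \cite[Theorem 3]{ST23}.

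\smallskip
{\bf Theorem} (Sardar--Tomar). {\em Assume \textup{(H1)}, that $B,B_1,G,H$ are hyperbolic, that $H\to G$ is injective, that the local groups are quasiconvex in $G$, and that $B_1\to B$ satisfies Mitra's criterion. Then $H\to G$ admits a Cannon-Thurston map, and $H$ is quasiconvex exactly when $\partial B_1\to\partial B$ is injective.}
\smallskip

With distorted local groups, the known cases were graphs of groups \cite{Mit,KS24}, and finite index local maps with $B_1\to B$ a qi embedding \cite{MS,KS20}. According to \cite{ST23}, the question was open in general even when $Y_1$ is a vertex. The next theorem contains both known cases and settles the vertex case under (H2).

\begin{theorem}\label{ct}
Assume \textup{(H1)} and \textup{(H2)}, and that $G$ is hyperbolic. Let $B_1$ be a connected, qi embedded subcomplex of $B$. Let $H<G$ preserve $B_1$, act cocompactly on it, and contain $G_x$ for every vertex $x$ of $B_1$. Then $H$ is hyperbolic and $H\to G$ admits a Cannon-Thurston map.

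In particular this holds for every local group, and for the group $H$ of the Question whenever $B_1\to B$ is a qi embedding.
\end{theorem}

The proof interpolates between $H$ and $G$ by the parts of $E$ lying over the $k$-neighbourhoods of $B_1$. These are uniformly hyperbolic and each is uniformly qi embedded in the next, which is enough to force Mitra's criterion.

We can also remove both CAT(0) hypotheses from the theorem of \cite{ST21}.

\begin{cor}\label{acylct}
Assume \textup{(H1)}, that $B$ and $B_1$ satisfy \textup{(H2)}, and that $G$ acts acylindrically. If $H\to G$ is injective and $B_1\to B$ satisfies Mitra's criterion, then $G$ and $H$ are hyperbolic and $H\to G$ admits a Cannon-Thurston map. It is a qi embedding if and only if $\partial B_1\to\partial B$ is injective.
\end{cor}

\begin{proof}
By Mitra's criterion and cocompactness, $B_1\to B$ is uniformly proper, so $H$ acts acylindrically on $B_1$. Apply Corollary \ref{acyl} to $G$ and $H$, and then the theorem of Sardar and Tomar.
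\end{proof}

One case is left open. We do not know whether Mitra's criterion for $B_1\to B$ suffices when the action is not acylindrical and $B_1$ is distorted in $B$.

\heading{The total space and its ultrapower.}

From now on (H1) and (H2) hold. Distances $d_B$ are measured in the $1$-skeleton of $B$, whose geodesic triangles are $\delta$-slim for a fixed integer $\delta\geq 1$. The action on $B$ is cocompact and without inversions.

We define a graph $E$ with a map $\pi:E\to B$. For each representative vertex $x$ take a copy of $G$, put $\pi(g)=gx$, and join $g$ to $gs$ by a {\em vertical} edge for each generator $s$ of $G_x$. Each fibre $E_x=\pi^{-1}(x)$ is then a Cayley graph of $G_x$. For one edge $xy$ in each orbit of edges of $B$, choose $p\in E_x$ and $p'\in E_y$, and add the $G$-orbit of a {\em horizontal} edge $pp'$. The lifts of an edge $e$ form a single $G_e$-orbit. The graph $E$ is connected and locally finite, and $G$ acts on it properly and cocompactly. It has the following properties.

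\begin{itemize}
\item[(E1)] The fibres are uniformly hyperbolic and uniformly properly embedded.
\item[(E2)] Any two lifts of an edge $e=xy$ are connected by a sequence of lifts of $e$ whose endpoints form uniform quasigeodesics in $E_x$ and $E_y$.
\item[(E3)] There is $r_0$ such that, if a loop in $E$ projects to a loop that is null-homotopic in a subcomplex $Z$, then in $\pi^{-1}(Z)$ it is a product of conjugates of loops with at most $r_0$ edges.
\end{itemize}

Here (E1) follows from cocompactness, and (E2) is obtained by following a geodesic of $G_e$. For (E3), attach discs to all loops in $\pi^{-1}(Z)$ with at most $r_0$ edges. For large $r_0$ the fibres become simply connected, and by (E2) the homotopy class of a path depends only on its endpoints and its projection. Backtracks and boundaries of triangles have null-homotopic lifts, and (E3) follows.

Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$; ``almost all $n$'' refers to $\omega$. Let $\sE,\sB,\sG$ be the ultrapowers. Their elements are sequences, identified when they agree for almost all $n$. Sets and paths given by sequences are called {\em internal}. The number of edges of an internal path is a hyperinteger, which may be finite or infinite.

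A {\em galaxy} is a connected component of the graph $\sE$, that is, a maximal set of vertices at finite distance from each other. By local finiteness the constant sequences form a galaxy, which we identify with $E$. By cocompactness, {\em every galaxy is a $\sG$-translate of $E$}. By (E1), two vertices of a fibre lie in one galaxy exactly when their distance in the fibre is finite.

Let $d_n$ be the path metric on $E$ in which horizontal edges have length $1$ and vertical edges have length $1/n$. Put $d(p,q)=\lim_\omega d_n(p_n,q_n)\in[0,\infty]$. The {\em length} $|\alpha|$ of an internal path $\alpha=(\alpha_n)$ is the $\omega$-limit of the $d_n$-lengths of the $\alpha_n$. We use the following kinds of paths.

\begin{itemize}
\item A {\em leg} is an internal geodesic of a fibre, possibly a single vertex. A leg with infinitely many edges meets infinitely many galaxies.
\item A {\em route} is a finite concatenation of legs and horizontal edges. We regard each of its vertices as lying on a leg. It is {\em reduced} if any two of its legs meet only finitely many common galaxies.
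\item If $d(p,q)\le m$, a sequence of $d_n$-geodesics from $p_n$ to $q_n$ is a route with at most $m+1$ legs. We call it a {\em geodesic route}.
\item A {\em chord} is a path with finitely many edges whose horizontal edges project to a geodesic of $\sB$.
\end{itemize}

Any two vertices $p,q$ of a galaxy are joined by a chord, since this is so in $E$. Its length is $d_B(\pi p,\pi q)$, which is at most the number of horizontal edges of any route from $p$ to $q$.

\begin{lemma}\label{parity}
Let $Z$ be a subcomplex of $\sB$. Let $\gamma$ be a closed route over $Z$ whose projection bounds a finite mod $2$ chain of triangles of $Z$. Then all but finitely many components of $\pi^{-1}(Z)$ meet an even number of legs of $\gamma$.
\end{lemma}

\begin{proof}
We work in the $\mathbb Z/2$-vector space of sets of components of $\pi^{-1}(Z)$, modulo finite sets. By (E1), two vertices of a fibre lie in the same component exactly when their fibre distance is finite. For $p,q$ in one fibre, let $\langle p,q\rangle$ be the set of components meeting a leg from $p$ to $q$. Geodesic triangles in a fibre are uniformly close to tripods. So $\langle p,q\rangle$ does not depend on the leg, and
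$$\langle p,q\rangle+\langle q,r\rangle+\langle r,p\rangle=0,$$
because only the component of the centre is counted an odd number of times. If $pp'$ and $qq'$ are lifts of the same edge of $Z$, then $\langle p,q\rangle=\langle p',q'\rangle$ by (E2) and stability of quasigeodesics.

Choose a vertex $b_x$ in each fibre. For an edge $e=xy$ of $Z$ with a lift $pp'$, put $\kappa(e)=\langle b_x,p\rangle+\langle b_y,p'\rangle$. By the two identities this is independent of the lift. Moreover, for any closed route over $Z$, the sum of the sets $\langle p,q\rangle$ over its legs equals the sum of $\kappa$ over its projection.

A triangle of $Z$ is a translate of a triangle of $B$, so its boundary lifts to a closed path with finitely many edges. Hence $\kappa$ sums to zero around every triangle, and therefore around $\pi\gamma$.
\end{proof}

A {\em tightening} of a route $\gamma$ is a reduced route obtained by replacing finitely many non-overlapping subpaths of $\gamma$ by chords. Its length is at most $|\gamma|$. The next lemma says that the galaxies are arranged like the points of a tree.

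\begin{lemma}\label{tree}
\textup{(a)} Let $\alpha$ be a reduced route, and let $\beta$ be a route whose first and last vertices lie in the same galaxies as those of $\alpha$. Then every galaxy meeting $\alpha$ meets $\beta$.

\textup{(b)} If $h=d_B(\pi p,\pi q)$ is finite, then $p$ and $q$ are joined by a reduced route with $h$ horizontal edges and $h+1$ legs.

\textup{(c)} Let $\alpha,\beta$ be tightenings of consecutive routes $\gamma_1,\gamma_2$. There are $u\in\alpha$ and $v\in\beta$ in one galaxy such that replacing the part of $\alpha\beta$ between $u$ and $v$ by a chord gives a tightening of $\gamma_1\gamma_2$.
\end{lemma}

\begin{proof}
(a) Close up $\alpha$ and $\beta$ by two chords. By (H2), Lemma \ref{parity} applies with $Z=\sB$. As $\alpha$ is reduced, all but finitely many galaxies meeting $\alpha$ meet $\beta$.

Suppose that the galaxy of some $u\in\alpha$ misses $\beta$. Then the hyperinteger graph distance $r$ from $u$ to the internal set $\beta$ is infinite. Since $\alpha$ ends at finite distance from $\beta$, it continues for at least $\lfloor r/2\rfloor$ edges after $u$. These edges contain an infinite piece of some leg. So they meet infinitely many galaxies, none of which meets $\beta$. This is a contradiction.

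(b) For each $n$, take a path from $p_n$ to $q_n$ with $h$ horizontal edges and as few vertical edges as possible. Its maximal vertical subpaths give $h+1$ legs. Suppose that two legs both meet distinct galaxies $s,t$, with $s$ before $t$ on the earlier leg. Pass from one leg to the other by a chord in $s$. This removes infinitely many vertical edges, adds finitely many, and does not increase the number of horizontal edges. That contradicts minimality.

(c) Let $\tau$ be a reduced route with the same endpoints as $\alpha\beta$. By (a), every vertex of $\tau$ is at finite graph distance from $\alpha\cup\beta$. The distance to $\alpha$ minus the distance to $\beta$ is an internal function on $\tau$. It starts $\le0$, ends $\ge 0$, and changes by at most $2$ along an edge. So the galaxy of some $w\in\tau$ contains vertices $u\in\alpha$ and $v\in\beta$. If $u$ is on an inserted chord of $\alpha$, move it to the start of that chord. If $v$ is on one of $\beta$, move it to the end.

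By (a), the galaxies meeting $\alpha$ before $u$ meet $\tau$ before $w$, and those meeting $\beta$ after $v$ meet $\tau$ after $w$. Only finitely many galaxies do both, since $\tau$ is reduced. So the new route is reduced.
\end{proof}

By (c) and induction, a route made of $L$ legs and horizontal edges has a tightening with fewer than $L$ inserted chords.

\heading{Comparing lengths in different fibres.}

\begin{lemma}\label{fix}
There is $K$ such that, for every $g$ of infinite order, any two vertices $x,y$ of $B_g$ are joined in $B_g$ by a path of length at most $Kd_B(x,y)$.
\end{lemma}

\begin{proof}
Pass to a power of $g$ that fixes $x$ and $y$. Lift a geodesic $c$ from $x$ to $y$ to a path $\tilde c$ in $E$, from $p$ to $q$ say. Let $f=(g^n)_n\in\sG$. Form a closed route from $\tilde c$, $f\tilde c$ and legs $[p,fp]$, $[q,fq]$. By (H2) its projection lies in, and bounds in, a finite subcomplex $Z$ with at most $Kd_B(x,y)$ edges, where $K=6A+2$.

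By Lemma \ref{parity}, infinitely many components of $\pi^{-1}(Z)$ meet both $[p,fp]$ and $[q,fq]$. Two of them have the same image in $Z$, and this image contains an embedded path $c'$ from $x$ to $y$. The two components lie in distinct galaxies, since they meet the same fibre. The leg $[p,fp]$ stays boundedly close to the quasigeodesic $\langle g\rangle p$. So these galaxies are $g^iE$ and $g^jE$ for hyperintegers $i,j$ with $i-j$ infinite.

Thus $c_1=g^{-i}c'$ and $c_2=g^{-j}c'$ are paths in $B$ from $x$ to $y$, and $g^{i_n-j_n}c_1=c_2$ for almost all $n$. Among these $n$ the exponent takes at least two values. Hence a nontrivial power of $g$ fixes $c_1$.
\end{proof}

By (H1), the function $x\mapsto\ell_x(g)$ changes by a uniformly bounded factor along an edge of $B_g$. So there is $\Lambda\ge1$ with
\begin{equation}\label{lip}
\ell_w(g)\le\Lambda^{d_B(x,w)}\ell_x(g)\qquad(x,w\in B_g).
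\end{equation}
If galaxies $s,t$ both meet the fibre over $x$, let $d_x(s,t)\in[0,\infty]$ be the length of a leg joining them in that fibre.

\begin{lemma}\label{compare}
\textup{(a)} If $s,t$ both meet the fibres over $x$ and $w$, then $d_w(s,t)\le\Lambda^{d_B(x,w)}d_x(s,t)$. If also the action is acylindrical with constant $k\le d_B(x,w)$, then $s=t$.

\textup{(b)} If $G(\YY)$ flares, there are $C_0$ and $\theta\in(0,1)$ with the following property. Suppose $s,t$ both meet the fibres over $x,y,w$, where $w$ is within $4\delta$ of a geodesic $[x,y]$ and at distance at least $m$ from $x$ and from $y$. Then
$$d_w(s,t)\le C_0\theta^m\big(d_x(s,t)+d_y(s,t)\big).$$
\end{lemma}

\begin{proof}
In (a) put $y=x$. After a translation $s=E$, so that $x,y,w\in B$. Let $P=G_x\cap G_y\cap G_w$, and write $t=fE$ with $f=(f_n)$. The triple $f^{-1}(x,y,w)$ lies in $B$, so $f_n^{-1}(x,y,w)$ is the same for almost all $n$. Multiplying $f$ on the right by an element of $G$, we may assume $f_n\in P$. In particular $s=t$ if $P$ is finite.

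For $z\in\{x,y,w\}$ fix $p_z\in E_z$, and let $|g|_z$ be the distance in $E_z$ from $p_z$ to $gp_z$. Then $d_z(s,t)=\lim_\omega|f_n|_z/n$.

We use a standard closing argument, in the manner of \cite{AMS}. There are a finite set $S\subset P$ and a constant $b$ such that every $g\in P$ satisfies
$$|g|_w\le\ell_w(ga)+b\quad\text{for some }a\in S.$$
This is clear if $P$ is finite. If $P$ is virtually infinite cyclic, arrange that $ga$ lies in a fixed cyclic subgroup of finite index. Otherwise let $S$ consist of high powers of three pairwise independent elements of infinite order. At most one $a\in S$ makes the Gromov product $(g^{-1}p_w\cdot ap_w)_{p_w}$ large, and at most one makes $(gp_w\cdot a^{-1}p_w)_{p_w}$ large. For a remaining $a$, the broken geodesic through $p_w,gp_w,gap_w,gagp_w,\dots$ has bounded Gromov products at its corners. This gives the inequality when $|g|_w$ is large, and it is trivial otherwise.

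On the other hand, $\ell_z(ga)\le|g|_z+|a|_z$. So an inequality $\ell_w\le\eta(\ell_x+\ell_y)$ on $P$ implies the same inequality for $|\cdot|_w,|\cdot|_x,|\cdot|_y$ up to an additive constant. That constant disappears when we divide by $n$ and pass to the limit. Now (a) follows from \eqref{lip}.

For (b), let $g\in P$ have infinite order. By Lemma \ref{fix}, a geodesic of $B_g$ from $x$ to $y$ is a uniform quasigeodesic of $B$. So it has a vertex $w'$ uniformly close to $w$. Let $m'\ge m-O(1)$ be the distance along it from $w'$ to the nearer end. If $m'\ge\nu$, then $\ell(g)$ at least doubles when we move $\nu$ steps from $w'$ in one of the two directions. Flaring then forces it to double again every $\nu$ steps in that direction, until we are within $\nu$ of an end. Thus in all cases
$$\ell_{w'}(g)\le\Lambda^\nu2^{-\lfloor m'/\nu\rfloor}\max\{\ell_x(g),\ell_y(g)\}.$$
Together with \eqref{lip} this gives $\ell_w\le C_0\theta^m(\ell_x+\ell_y)$ on $P$, with $\theta=2^{-1/\nu}$.
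\end{proof}

We shall apply this lemma through a {\em covering principle}. Let $\sigma$ be a leg over $w$. The length of the part of $\sigma$ before a vertex depends only on the galaxy of that vertex, and takes every real value in $[0,|\sigma|]$. Hence, if the galaxies meeting $\sigma$ are covered by finitely many sets, then $|\sigma|$ is at most the sum of the $d_w$-diameters of these sets.

In particular, suppose that every galaxy meeting $\sigma$ meets one of finitely many routes $\beta_i$ lying over the $r$-ball about $w$. Using one set for each of their legs, Lemma \ref{compare}(a) gives
\begin{equation}\label{cover}
|\sigma|\le\Lambda^r\sum_i|\beta_i|.
\end{equation}

\heading{The combination theorem.}

A {\em filling} of a closed route $\gamma$ is a finite family of closed routes $\gamma_i$ such that $\gamma_n=\sum_i\gamma_{i,n}$ as $1$-chains for almost all $n$. Its {\em cost} is $\sum_i(|\gamma_i|+1)^2$. The {\em hull} of a set of vertices of $B$ or $\sB$ is the union of all geodesics between them.

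\begin{prop}\label{fill}
Suppose that $G(\YY)$ flares. Let $\gamma$ be a closed route made of $L\ge2$ pieces, each a horizontal edge or a leg of length at most $1$. Then $\gamma$ has a filling of cost $O(L^{3/2})$ that lies over the $4\delta$-neighbourhood of the hull of $\pi\gamma$.
\end{prop}

\begin{proof}
{\em Step 1. Let $h,h'$ be chords of length at most $2L$. Suppose their first vertices are joined by a route of length at most $m$, where $m\geq1$, and so are their last vertices. Then the resulting quadrilateral has a filling of cost $O(m^2+L)$.}

Let $\alpha,\beta$ be geodesic routes joining the first and the last vertices respectively. Let $z\in h$ be such that $\pi z$ is at distance at least $(2\delta+2)m$ from both ends of $\pi h$. Geodesic quadrilaterals are $2\delta$-slim, so $\pi z$ is within $2\delta$ of $\pi h'$. By Lemma \ref{tree}(b) there is a reduced route $\tau$ from $z$ to $h'$ with at most $2\delta$ horizontal edges and $2\delta+1$ legs. Compare $\tau$ with the route that follows $h$, $\alpha$ and $h'$. Each chord lies in a single galaxy, so by Lemma \ref{tree}(a) every galaxy meeting $\tau$ meets $\alpha$. Likewise it meets $\beta$.

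Take legs of $\tau,\alpha,\beta$, lying over $w,x,y$ respectively. By slimness again, $w$ is within $4\delta$ of $[x,y]$. It is at distance at least $m$ from $x$ and $y$. By Lemma \ref{compare}(b), the galaxies meeting all three legs form a set of $d_w$-diameter at most $2mC_0\theta^m$. By the covering principle, each leg of $\tau$ has length at most $2m(m+1)^2C_0\theta^m$. So $|\tau|$ is bounded independently of $m$.

Choose one such $\tau$ for each eligible vertex of $\pi h$. These routes express the quadrilateral as a sum of $O(L)$ closed routes of bounded length and two of length $O(m)$. Here the side on $h'$ of each is a chord, so it is no longer than the other three sides together. If no vertex is eligible, the quadrilateral itself has length $O(m)$.

\smallskip
{\em Step 2. Let $\alpha,\beta$ be reduced routes of length at most $L$ with the same first vertex, whose last vertices are joined by a chord. Then the resulting closed route has a filling of cost $O(L^{3/2})$.}

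Put $m=2\sqrt L$. Cut $\alpha$ at vertices $u_1,u_2,\dots$ into $O(\sqrt L)$ parts of length at most $m$. Apply Lemma \ref{tree}(a) successively to the parts of $\alpha$ and $\beta$ beyond the previous cut. This gives vertices $v_1,v_2,\dots$, in this order on $\beta$, with $v_i$ in the galaxy of $u_i$. Join $u_i$ to $v_i$ by a chord. Now subdivide each resulting quadrilateral in the same way, with $\alpha$ and $\beta$ exchanged. We obtain $O(\sqrt L)$ quadrilaterals as in Step 1, each of cost $O(L)$.

\smallskip
{\em Step 3.} We show that any route made of $L$ pieces has a tightening which, together with the route, has a filling of cost at most $F(L)=O(L^{3/2})$. A single piece is its own tightening. In general, tighten the two halves and combine them by Lemma \ref{tree}(c). The part that is cut off is as in Step 2. So we may take
$$F(L)=F(\lfloor L/2\rfloor)+F(\lceil L/2\rceil)+O(L^{3/2}),$$
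which gives the claim. For closed $\gamma$, tighten its two halves and apply Step 2 to the two tightenings.

All the tightenings lie over the hull of $\pi\gamma$. The chords of Step 2 join points on tightenings, so they lie over the $2\delta$-neighbourhood of the hull. The routes $\tau$ go at most $2\delta$ further.
\end{proof}

That subquadratic filling forces hyperbolicity is a principle of Gromov. We implement it by testing loops against a pair of Lipschitz functions (compare \cite{Ger,Wen}). We also need Gromov's Cartan--Hadamard theorem, in the form of \cite[Theorem A.1]{Cou}:

\smallskip
{\em Let $\varrho>10^7\epsilon$. Suppose that all $\varrho$-balls of a length space satisfy the four-point inequality with constant $\epsilon$, and that its fundamental group is normally generated by loops of diameter less than $10^{-5}\varrho$. Then the space is $300\epsilon$-hyperbolic.}
\smallskip

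Fix $c\ge0$ and $D\ge1$. Call a set $N$ of vertices of $B$ {\em admissible} if it is $c$-quasiconvex and spans a connected subgraph. Write $N^{+r}$ for its $r$-neighbourhood. Let $R_n(N)$ be the graph on the vertices of $E$ over $N$ in which $p,q$ are adjacent when $d_n(p,q)\le D$. It is connected and locally finite.

Fix $D'$ so large that, for every admissible $N$, the set $N^{+D'}$ contains the $4\delta$-neighbourhood of the hull of $N^{+D}$, and every loop in $N^{+D}$ is null-homotopic in the subcomplex spanned by $N^{+D'}$. For the second requirement, cone the loop off by geodesics, cut the thin triangles into loops of bounded length, and use (H2).

A {\em $C$-retraction} for $(N,n)$ is a map $\rho$ from the vertices over $N^{+D'}$ to the vertices over $N$, equal to the identity over $N$, such that
$$d_n(p,q)\le1\ \Longrightarrow\ d_{R_n(N)}(\rho p,\rho q)\le C.$$

\begin{prop}\label{hyp}
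Suppose that $G(\YY)$ flares. For every $C$ there is $\delta_0$ such that, for almost all $n$, the graph $R_n(N)$ is $\delta_0$-hyperbolic for every admissible $N$ that has a $C$-retraction.
\end{prop}

\begin{proof}
The implied constants below do not depend on $n$, $N$ or $L$. Write $R=R_n(N)$, and extend $\rho$ over the edges of $E$ by geodesics of $R$. A path of $d_n$-length $l$ splits into at most $2l+1$ subpaths of $d_n$-length at most $1$. So its image under $\rho$ has diameter $O(l+1)$.

For an edge loop $\gamma$ in $R$, let $\hat\gamma$ be the loop in $E$ obtained by replacing each edge by a $d_n$-geodesic. It lies over $N^{+D}$. The loops $\gamma$ and $\rho\hat\gamma$ differ by one loop of bounded diameter for each edge of $\gamma$. Applying (E3) to $\hat\gamma$, we see that $\pi_1(R)$ is normally generated by loops of bounded diameter.

We claim that there is $C'$ such that, for each fixed $L$ and almost all $n$, all geodesic triangles of perimeter at most $L$ with corners at vertices, in all these graphs $R$, are $C'L^{3/4}$-slim. It suffices to prove such a bound, for almost all $n$, along an arbitrary sequence of triangles $\Delta_n\subset R_n(N_n)$.

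The closed route $(\hat\Delta_n)$ has $O(L)$ pieces. Apply Proposition \ref{fill} and then $\rho$. For almost all $n$, this writes the $1$-chain $\Delta_n$ as a sum of loops $\eta_i$ in $R$ with
$$\sum_i(\operatorname{diam}\eta_i)^2=O(L^{3/2}).$$
Let $u$ be a point on a side $[a,b]$ of $\Delta_n$, at distance $r$ from the other two sides. The map
$$\Phi:R\to\mathbb R^2,\qquad \Phi(z)=\big(d_R(a,z),\ \max\{r-d_R(u,z),0\}\big)$$
is $2$-Lipschitz. It sends $[a,b]$ to the graph of a tent function of height $r$, and the other two sides into the horizontal axis. So $\Phi\Delta_n$ winds once around every interior point of a Euclidean triangle of area $r^2$. Winding numbers are additive, so each such point lies in the convex hull of some $\Phi\eta_i$. Comparing areas gives $r^2=O(L^{3/2})$, which proves the claim.

It follows that balls of radius $L/10$ satisfy the four-point inequality with constant $O(L^{3/4})$. For one sufficiently large $L$, the Cartan--Hadamard theorem applies.
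\end{proof}

\begin{proof}[Proof of Theorem \ref{comb}]
Suppose that $G(\YY)$ flares. Apply Proposition \ref{hyp} with $N$ the set of all vertices and $\rho$ the identity. The group $G$ acts properly and cocompactly on $R_n(N)$, so it is hyperbolic.

Conversely, suppose that $E$ is hyperbolic. Let $x_{-\nu},\dots,x_\nu$ be a geodesic of $B_g$, and replace $g$ by a power that fixes it. Let $\lambda_i$ be a geodesic line of $E_{x_i}$ from the repelling to the attracting point of $g$. The corresponding line in the stabilizer of the edge $x_ix_{i+1}$ gives, as in (E2), uniform quasigeodesics uniformly close to $\lambda_i$ and $\lambda_{i+1}$. Sample these at a large uniform spacing and interpolate linearly. We get an increasing homeomorphism $\lambda_i\to\lambda_{i+1}$ that moves points a uniformly bounded distance in $E$.

So each $a_0\in\lambda_0$ determines a sequence of points $a_i\in\lambda_i$. It is a uniform quasigeodesic of $E$, because $d_B(x_i,x_j)\ge|i-j|/K$ by Lemma \ref{fix}. By slimness of quadrilaterals in $E$ and (E1), there is $W_0$ with the following property. Given $W$, if $\nu$ is large in terms of $W$ and two such sequences are $W$-close at both ends, then they are $W_0$-close on $\lambda_0$. Take $W=4W_0$ and fix such a $\nu$.

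For an interval $I\subset\lambda_0$, let $|I|_i$ be the length of its image in $\lambda_i$. Cut $I$ into intervals $J$ with $|J|_{-\nu}+|J|_\nu=W$, and one remainder. This gives
$$|I|_0\le\tfrac14\big(|I|_{-\nu}+|I|_\nu\big)+W_0.$$
Let $I$ run from $a_0$ to a point of $\lambda_0$ nearest to $g^ja_0$. By (E1), its image in $\lambda_i$ ends within a distance of $g^ja_i$ that is bounded independently of $j$. So $|I|_i/j\to\ell_{x_i}(g)$ as $j\to\infty$. Hence $4\ell_{x_0}(g)\le\ell_{x_{-\nu}}(g)+\ell_{x_\nu}(g)$, which implies flaring.
\end{proof}

\begin{proof}[Proof of Corollary \ref{acyl}]
Let $k$ be the acylindricity constant. By Lemma \ref{fix} every $B_g$ has diameter at most $Kk$. So flaring holds vacuously and $G$ is hyperbolic.

Let $\sigma$ be a leg from $p$ to $q$ with $d(p,q)$ finite. By Lemma \ref{tree}(a), each galaxy meeting $\sigma$ meets a geodesic route from $p$ to $q$. By Lemma \ref{compare}(a), a leg of that route over a vertex at distance at least $k$ from $\pi\sigma$ shares at most one galaxy with $\sigma$. So the covering principle gives $|\sigma|\le\Lambda^kd(p,q)$.

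Now fix $L$, and mark every $n$th vertex of a geodesic in a fibre. By the last inequality, for almost all $n$ all such sequences are $L$-local quasigeodesics in $R_n(B^{(0)})$, with constants independent of $L$. This graph is $\delta_0$-hyperbolic with $\delta_0$ independent of $n$. For large $L$ the sequences are therefore uniform quasigeodesics \cite[Ch.~3]{CDP}. So the vertex groups are qi embedded in $G$, and by (H1) so are all the local groups.
\end{proof}

\heading{Cannon-Thurston maps.}

Assume the hypotheses of Theorem \ref{ct}. By Theorem \ref{comb}, $G(\YY)$ flares. Put $\psi(x)=d_B(x,B_1)$, and let $N_k$ be the set of vertices with $\psi\le k$. Since $B_1$ is quasiconvex, slimness of quadrilaterals gives an integer $c\ge1$ such that every vertex $w$ of a geodesic $[x,y]$ satisfies
\begin{equation}\label{convex}
\psi(w)\le\max\{\psi(x)-d_B(x,w),\ \psi(y)-d_B(y,w),\ 0\}+c.
\end{equation}
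So all $N_k$ are admissible for this $c$. Take $D=2c+1$, and take $D'\ge D+c$ as above. The next lemma plays the role of Mitra's retraction \cite{Mit}.

\begin{lemma}\label{retract}
There is $C$ such that, for almost all $n$, the set $N_k$ has a $C$-retraction for $k=0$ and for every $k\ge c$.
\end{lemma}

\begin{proof}
Let $p$ lie over $N_k^{+D'}$. Lift a shortest path from $\pi p$ to $N_k$ to a path $\alpha_p$ that starts at $p$ and has geodesic vertical subpaths. Let $p'$ be the first vertex of $\alpha_p$ within $d_n$-distance $D''=D'+2c+1$ of $\pi^{-1}(N_k)$. Let $\rho(p)$ be a vertex over $N_k$ that is $d_n$-closest to $p'$. Then $\rho$ is the identity over $N_k$.

Take arbitrary sequences $k_n,p_n,q_n$ of the allowed kind with $d_n(p_n,q_n)\le1$. Let $N$ be the internal set $(N_{k_n})$, let $U=\pi^{-1}(N)$, and let $d_R$ be the $\omega$-limit of the metrics of the graphs $R_n(N_{k_n})$. It suffices to bound $d_R(\rho p,\rho q)$ independently of the sequences. We first check three facts.

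\begin{itemize}
\item[(i)] Vertices of $N$ at finite distance $r$ are joined in $N$ by a path of length $O(r+1)$.
\item[(ii)] If $u,v\in U$ lie in one galaxy, then $d_R(u,v)=O(d_B(\pi u,\pi v)+1)$.
\item[(iii)] If a galaxy meets $U$, then each of its vertices over $N^{+D'}$ is within $d$-distance $D'+2c$ of $U$.
\end{itemize}

Suppose first that $k_n=0$ for almost all $n$. Then (i) holds because $B_1$ is qi embedded. The group $H$ has finitely many orbits of vertices over $B_1$, so a galaxy meeting $U$ is a ${}^*H$-translate of $E$. In $E$ we get (ii) by lifting a geodesic of $B_1$, and (iii) by lifting a shortest path to $B_1$.

Suppose next that $k_n\ge c$. For (i), move each of the two vertices $c$ steps towards $B_1$, stopping if $B_1$ is reached. By \eqref{convex}, a geodesic between the new vertices lies in $N$. For (ii), \eqref{convex} shows that a chord from $u$ to $v$ lies over $N$ except within distance $c$ of its ends, and $D>2c$. For (iii), take a chord from the given vertex to $U$. If it is longer than $D'+2c$, then by \eqref{convex} it is in $U$ after $D'+c$ horizontal edges.

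From these we deduce a fourth fact.

\begin{itemize}
\item[(iv)] If $u,v\in U$ and $d(u,v)\le r$, then $d_R(u,v)$ is bounded in terms of $r$.
\end{itemize}

By (i), $u$ and $v$ are joined over $N$ by a route with $O(r+1)$ legs and horizontal edges. It has a tightening made of $O(r+1)$ legs over $N$, horizontal edges over $N$, and chords with endpoints in $U$. Every galaxy meeting the tightening meets a geodesic route from $u$ to $v$, by Lemma \ref{tree}(a). So \eqref{cover} bounds the lengths of the legs, and (ii) deals with the chords. This proves (iv).

Since $d(p',\rho p)$ and $d(q',\rho q)$ are at most $D''$, it remains to bound $d(p',q')$. Let $\tau$ be a reduced route from $p'$ to $q'$ as in Lemma \ref{tree}(b); it has at most $2D'+1$ horizontal edges. Let $\beta_1,\beta_2,\beta_3$ be geodesic routes from $p$ to $q$, from $p'$ to $\rho p$, and from $q'$ to $\rho q$. We claim that every galaxy $t$ meeting $\tau$ meets some $\beta_i$.

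Suppose not. Compare $\tau$ with a route that follows $\beta_2$, then a route over $N$, then $\beta_3$ backwards. Lemma \ref{tree}(a) shows that $t$ meets $U$. Next compare $\tau$ with the route that follows $\alpha_p$ back to $p$, then $\beta_1$, then $\alpha_q$ up to $q'$. This shows that $t$ contains a vertex of $\alpha_p$ strictly before $p'$, or one of $\alpha_q$ strictly before $q'$. By (iii), this contradicts the choice of $p'$ or $q'$.

So the claim holds, and \eqref{cover} bounds the legs of $\tau$, and hence $d(p',q')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ct}]
Fix one $n$ for which Lemma \ref{retract} and Proposition \ref{hyp} both apply. Put $R_k=R_n(N_k)$ and $R_\infty=R_n(B^{(0)})$. The graphs
$$R_0\subset R_c\subset R_{c+1}\subset\dots\subset R_\infty$$
are all $\delta_0$-hyperbolic, and each is a full subgraph of $R_\infty$. The groups $H$ and $G$ act properly and cocompactly on $R_0$ and $R_\infty$ respectively. In particular $H$ is hyperbolic. We verify Mitra's criterion for $R_0\to R_\infty$.

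Since $D'\geq D+c$, the retractions give $(2D+1)C$-Lipschitz left inverses to $R_0\to R_c$ and to each $R_k\to R_{k+1}$, $k\geq c$. So these inclusions are qi embeddings with uniform constants.

Fix $o\in R_0$ and put $s_k=\lfloor k/(3D)\rfloor$. An edge of $R_\infty$ changes $\psi\circ\pi$ by at most $D$. So the balls of radius $s_k$ about $o$ in $R_k$ and in $R_\infty$ coincide as metric spaces.

For $p\in R_0$ and $k\ge c$, choose a geodesic of $R_k$ from $o$ to $p$. Let $a_k(p)$ be its vertex at distance $s_k$ from $o$, or $p$ itself if the geodesic is shorter. Then $a_c(p)=o$, and
\begin{equation}\label{radius}
d_{R_\infty}(o,a_k(p))=\min\{s_k,\ d_{R_\infty}(o,p)\}.
\end{equation}
The same formula holds for this distance in $R_j$, for any $j\ge k$.

The chosen geodesic of $R_k$ is a uniform quasigeodesic of $R_{k+1}$. So $a_k(p)$ lies within a uniform distance $M$ of the chosen geodesic of $R_{k+1}$. By \eqref{radius}, it lies within $2M+1$ of $a_{k+1}(p)$. Thus the sequence $a_c(p),a_{c+1}(p),\dots$ has bounded steps, and it moves away from $o$ at a linear rate until it reaches $p$. Up to that time it is a uniform quasigeodesic of $R_\infty$. Hence every $a_k(p)$ lies uniformly close to any geodesic of $R_\infty$ from $o$ to $p$.

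Now fix $k$. The inclusion $R_0\to R_k$ is a qi embedding of hyperbolic graphs. So if a geodesic $[p,q]$ of $R_0$ is sufficiently far from $o$, then $(p\cdot q)_o\ge s_k$ in $R_k$. In that case $a_k(p)$ and $a_k(q)$ are at distance $s_k$ from $o$ and at distance $O(\delta_0)$ from each other. By the previous paragraph, $(p\cdot q)_o\ge s_k-O(1)$ in $R_\infty$, with an error independent of $k$. So every geodesic of $R_\infty$ from $p$ to $q$ stays at distance at least $s_k-O(1)$ from $o$. Since $s_k\to\infty$, Mitra's criterion holds.
\end{proof}

\heading{Some examples.}

(1) {\em Polygons of groups.} Take a simple complex of groups satisfying (H1) over a polygon with at least five sides. Assume that at each corner the two edge groups intersect exactly in the face group. The vertex links are then bipartite graphs of girth at least $4$. Metrize the polygon as a right-angled hyperbolic polygon. By \cite[II.12.28]{BH} the complex of groups is developable and $B$ is CAT($-1$), so (H2) holds after triangulating. Thus $G$ is hyperbolic exactly when $G(\YY)$ flares.

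Let $Y_1$ be a side. Two lifts of $Y_1$ at a common vertex make an angle of at least $\pi$. So the Bass-Serre tree of the amalgam $H$ embeds isometrically in $B$, and $H\to G$ is injective. If $G$ is hyperbolic, Theorem \ref{ct} shows that $H$ is hyperbolic and has a Cannon-Thurston map. This is the non-acylindrical counterpart of the polygon example of \cite{ST21}.

\smallskip
(2) {\em Hyperbolicity of $B$ does not suffice in Theorem \ref{comb} or Corollary \ref{acyl}.} Martin and Osajda \cite{MO} observed that $\mathbb Z^2$ acts acylindrically on the join of two lines. Here is a variant with trivial edge groups. Triangulate the square grid in the plane equivariantly, and cone off every horizontal and every vertical grid line. The result is simply connected and bounded, hence hyperbolic. The action of $\mathbb Z^2$ is cocompact and acylindrical, with cyclic vertex groups and trivial edge groups, and it flares vacuously. But $\mathbb Z^2$ is neither hyperbolic nor hyperbolic relative to the coordinate subgroups. So the statements on finite edge groups announced in \cite{ST21} also need a further hypothesis on $B$.

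\smallskip
(3) {\em Hyperbolicity of $B$ does not suffice in Theorem \ref{ct}.} Baker and Riley \cite{BR} constructed hyperbolic groups $H<G$ with no Cannon-Thurston map. Take the Cayley complex of a finite presentation of $G$ whose generators include generators of $H$, and subdivide it. Cone off the Cayley graph of each coset of $H$, and also cone off the whole Cayley complex. The result is simply connected and bounded. The stabilizers of the cone vertices are $G$ and the conjugates of $H$, and all other stabilizers are trivial. After further subdivision we obtain a complex of groups satisfying (H1), with $B$ and $G$ hyperbolic, in which the vertex group $H$ has no Cannon-Thurston map. So without a hypothesis such as (H2), the answer to \cite[Problem 2]{ST23} is negative already for a vertex.

\begin{thebibliography}{Mar15}

\bibitem[AMS95]{AMS} H.~Abels, G.~A.~Margulis and G.~A.~Soifer. Semigroups containing proximal linear maps. {\em Israel J. Math.} 91, 1--30, 1995.

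\bibitem[Ali25]{Ali} D.~Alizadeh. Combining relatively hyperbolic groups over a complex of groups. arXiv:2510.02602.

\bibitem[BF92]{BF} M.~Bestvina and M.~Feighn. A combination theorem for negatively curved groups. {\em J. Diff. Geom.} 35, 85--101, 1992.

\bibitem[BH99]{BH} M.~Bridson and A.~Haefliger. {\em Metric spaces of non-positive curvature}. Grundlehren 319, Springer, 1999.

\bibitem[BR13]{BR} O.~Baker and T.~Riley. Cannon-Thurston maps do not always exist. {\em Forum Math. Sigma} 1, e3, 2013.

\bibitem[CDP90]{CDP} M.~Coornaert, T.~Delzant and A.~Papadopoulos. {\em G\'eom\'etrie et th\'eorie des groupes}. Lecture Notes in Math. 1441, Springer, 1990.

\bibitem[Cou13]{Cou} R.~Coulon. Small cancellation theory and Burnside problem. arXiv:1302.6933.

\bibitem[Ger98]{Ger} S.~M.~Gersten. Cohomological lower bounds for isoperimetric functions on groups. {\em Topology} 37, 1031--1072, 1998.

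\bibitem[Kap07]{Kap} M.~Kapovich. Problems on boundaries of groups and Kleinian groups. Problem list, 2007.

\bibitem[KS20]{KS20} S.~Krishna and P.~Sardar. Pullbacks of metric bundles and Cannon-Thurston maps. arXiv:2007.13109.

\bibitem[KS24]{KS24} M.~Kapovich and P.~Sardar. {\em Trees of hyperbolic spaces}. Math. Surveys and Monographs, AMS, 2024.

\bibitem[Mar14]{Mar14} A.~Martin. Non-positively curved complexes of groups and boundaries. {\em Geom. Topol.} 18, 31--102, 2014.

\bibitem[Mar15]{Mar15} A.~Martin. Combination of universal spaces for proper actions. {\em J. Homotopy Relat. Struct.} 10, 803--820, 2015.

\bibitem[Mit98]{Mit} M.~Mitra. Cannon-Thurston maps for trees of hyperbolic metric spaces. {\em J. Diff. Geom.} 48, 135--164, 1998.

\bibitem[MO18]{MO} A.~Martin and D.~Osajda. A combination theorem for combinatorially non-positively curved complexes of hyperbolic groups. arXiv:1807.10016.

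\bibitem[MS12]{MS} M.~Mj and P.~Sardar. A combination theorem for metric bundles. {\em Geom. Funct. Anal.} 22, 1636--1707, 2012.

\bibitem[PP17]{PP} A.~Pal and S.~Paul. Complex of relatively hyperbolic groups. arXiv:1703.03948.

\bibitem[ST21]{ST21} P.~Sardar and R.~Tomar. Research announcement: A combination theorem for acylindrical complexes of hyperbolic groups and Cannon-Thurston maps. arXiv:2107.04985.

\bibitem[ST23]{ST23} P.~Sardar and R.~Tomar. On geometry of coned-off spaces and Cannon-Thurston maps. arXiv:2303.01050.

\bibitem[Wen08]{Wen} S.~Wenger. Characterizations of metric trees and Gromov hyperbolic spaces. {\em Math. Res. Lett.} 15, 1017--1026, 2008.

\end{thebibliography}
\end{document}
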